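\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\OO}{{\cal O}}
\newcommand{\LL}{{\cal L}}
\newcommand{\BB}{{\cal B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ai}{\operatorname{Ai}}
\newcommand{\Bi}{\operatorname{Bi}}
\newcommand{\pd}{\partial}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large\bf Sine, Airy and Pearcey universality in the two-matrix model\\[3pt]
with arbitrary polynomial potentials}

\bigskip
{\bf Abstract}
\end{center}
The local eigenvalue statistics of the Hermitian two-matrix model have been known only for special potentials or for weak coupling. We treat arbitrary polynomial potentials. The correlation kernel converges to the sine kernel wherever the limiting density is positive, and to the Airy kernel at every edge given by a simple non-singular branch-point of the spectral curve. At a non-singular cusp, where three sheets meet, its double scaling limit is the Pearcey kernel. The same holds for the model with a polynomial potential and an external source with boundedly many distinct eigenvalues. The proof rests on the higher loop equations and uses no Riemann--Hilbert analysis.

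\tableofcontents

\section{Introduction}

In the Hermitian one-matrix model the eigenvalue correlations on the scale of the mean spacing do not depend on the potential. They are given by the sine kernel in the bulk and by the Airy kernel at a regular edge \cite{PS,DKMVZ}. The same has long been expected of the two-matrix model \cite{IZ}
\begin{equation}\label{eq:model}
 {\rm d}P(A,B)=\frac1{\cal Z}\,e^{-N\tr(V(A)+W(B)-AB)}\,{\rm d}A\,{\rm d}B .
\end{equation}
Its spectral curve has more than two sheets, and cusps with Pearcey statistics can also occur.

The eigenvalues of $A$ form a determinantal process \cite{EM}, and its kernel is encoded in a Riemann--Hilbert problem whose size grows with the degree of $W$ \cite{BEH,KM}. The asymptotic analysis of that problem was carried out for even $V$ and even quartic $W$ by Duits, Kuijlaars and Mo \cite{DK,Mo,DKM}; see \cite{DG,GZ} for critical cases. A quadratic potential reduces \eqref{eq:model} to a one-matrix model, possibly with a Gaussian matrix added. Figalli and Guionnet \cite{FG} treated weakly coupled matrices by transport. For the related model with an external source, universality is known for the Gaussian potential \cite{BH,TW,BK} and for even potentials with a symmetric two-point source \cite{BDK}. For a general potential and a two-point source, \cite{MFS} describes the global regime. To our knowledge the problem has remained open for general potentials in both models.

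Our starting point is the work of Prats Ferrer on the Cauchy matrix model \cite{PF}, later generalized in \cite{BE}. He observed that a branch-point joining three sheets need not be a singularity of the curve, and that the loop equations can still be solved there. At a simple branch-point the remaining sheet drops out and a quadratic equation suffices, while at a point joining three sheets the cubic equation must be kept. In both cases the unknown single-valued coefficients of the equations never have to be computed. In \cite{PF} this idea produces the formal topological expansion. We apply it to a convergent integral, on the scale of individual eigenvalues, where that expansion is no longer valid.

Put $\hbar=1/N$ and write $\av{\,\cdot\,}$ for the average. Let $\varepsilon=1$ for the model \eqref{eq:model} and $\varepsilon=0$ for the external source model; the hypotheses on both are given in section \ref{sec:model}. The spectral curve at finite $N$ is the zero set of the real polynomial
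\begin{equation}\label{eq:EN}
 E_N(x,\sigma)=\sigma\,(W'(y)-\varepsilon x)+\varepsilon
 -\hbar\av{\tr\frac{V'(x)-V'(A)}{x-A}\,\frac{W'(y)-W'(B)}{y-B}},\qquad y=V'(x)-\sigma .
\end{equation}
Let $N\to\infty$ along a sequence on which the mean eigenvalue distribution of $A$ converges weakly. Every sequence has such a subsequence.\footnote{For fixed potentials of degree at least four in \eqref{eq:model}, the whole sequence converges by a theorem of Guionnet \cite{Gu}. Our proofs do not use this.} We shall see that $E_N$ then tends to a polynomial $E$, that the limiting distribution has a continuous density $\rho$, and that $m(x)=\int\rho(a)\,{\rm d}a/(x+i0-a)$ satisfies $E(x,m(x))=0$.

Fix $x_0\in\R$ and put $\sigma_0=\re m(x_0)$. We call $x_0$ a {\em non-singular branch-point} with branching number $n_b=r-1\ge1$ if $\rho(x_0)=0$, if $\sigma_0$ is a root of $E(x_0,\cdot)$ of multiplicity $r$, and if $\pd_xE(x_0,\sigma_0)\ne0$. Near such a point the curve is
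\begin{equation}\label{eq:kappa}
 x-x_0\sim\kappa\,(\sigma-\sigma_0)^r,\qquad \kappa=-\frac{\pd_\sigma^rE(x_0,\sigma_0)}{r!\,\pd_xE(x_0,\sigma_0)} .
\end{equation}
For $r=2$ and $\kappa>0$ this is a right edge, with $\rho(x)\sim\frac1\pi((x_0-x)/\kappa)^{1/2}$. Left edges reduce to right edges by $(A,B)\to(-A,-B)$. For $r=3$ and $\kappa>0$ it is a cusp, with $\rho(x)\sim\frac{\sqrt3}{2\pi}|(x-x_0)/\kappa|^{1/3}$ on both sides. In these two cases we define the real point $(x_N,\sigma_N)\to(x_0,\sigma_0)$ and the length $\ell$ by
\begin{equation}\label{eq:centre}
 E_N(x_N,\sigma_N)=\pd_\sigma^{r-1}E_N(x_N,\sigma_N)=0,\qquad \ell=(\kappa\hbar^r)^{1/(r+1)} .
\end{equation}
The point exists and is locally unique by the implicit function theorem. If instead $\rho(x_0)>0$, we take any real sequence $x_N\to x_0$, together with $\sigma_N=\sigma_0$ and $\ell=\hbar/\rho(x_0)$. In all cases the correlation kernel $K_N$ of the eigenvalues of $A$ is rescaled to
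\begin{equation}\label{eq:Khat}
 \widehat K_N(\zeta,\omega)=\ell\,e^{-N\sigma_N\ell(\zeta-\omega)}K_N(x_N+\ell\zeta,\,x_N+\ell\omega).
\end{equation}
The exponential factor does not affect the correlation functions. Our main result is the following.

\medskip\noindent{\bf Theorem.} {\em The following limits hold uniformly on compact subsets of $\C^2$.
\begin{itemize}
\item[(a)] At every point with $\rho(x_0)>0$,
\begin{equation}\label{eq:sine}
 \widehat K_N(\zeta,\omega)\to\frac{\sin\pi(\zeta-\omega)}{\pi(\zeta-\omega)} .
\end{equation}
\item[(b)] At every non-singular branch-point with $n_b=1$ and $\kappa>0$,
\begin{equation}\label{eq:airy}
 \widehat K_N(\zeta,\omega)\to\frac{\Ai(\zeta)\Ai'(\omega)-\Ai'(\zeta)\Ai(\omega)}{\zeta-\omega} .
\end{equation}
\item[(c)] At a non-singular branch-point with $n_b=2$ and $\kappa>0$, suppose that
\begin{equation}\label{eq:tau}
 \tau_N=\sqrt{N/\kappa}\;\frac{\pd_\sigma E_N(x_N,\sigma_N)}{\pd_xE_N(x_N,\sigma_N)}
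\end{equation}
tends to a finite limit $\tau$. Then
\begin{equation}\label{eq:pearcey}
 \widehat K_N(\zeta,\omega)\to
 \frac{\psi''(\zeta)q(\omega)-\psi'(\zeta)q'(\omega)+\psi(\zeta)q''(\omega)-\tau\psi(\zeta)q(\omega)}{\zeta-\omega},
\end{equation}
where
\begin{equation}\label{eq:pq}
 \psi(\zeta)=\frac1{2\pi}\int_\R e^{-\frac{s^4}4-\frac{\tau s^2}2+is\zeta}\,{\rm d}s,\qquad
 q(\omega)=\frac1{2\pi i}\Big(\int_{\cal C}-\int_{\bar{\cal C}}\Big)
 e^{\frac{\lambda^4}4-\frac{\tau\lambda^2}2-\omega\lambda}\,{\rm d}\lambda .
\end{equation}
Here ${\cal C}$ runs along two rays from $\infty e^{-3\pi i/4}$ through $0$ to $\infty e^{-\pi i/4}$, and $\bar{\cal C}$ is its complex conjugate.
\end{itemize}}

No symmetry, convexity, smallness or one-cut condition is imposed, and nothing is assumed about the curve away from $x_0$. The potentials may depend on $N$, and the hypothesis on $\tau_N$ is the tuning of the double scaling limit. Both $x_N$ and $\tau_N$ are read off from the finite-$N$ curve; we do not estimate the rate at which $E_N$ tends to $E$.

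Several other ingredients have precedents. The polynomial \eqref{eq:EN} is that of the master loop equation \cite{St,Ey,BeE1}. Differential equations for two-point wave functions are derived from higher loop equations, as formal series, in \cite{EGMO}. Loop equations are used in \cite{BMP} to prove local laws, and in \cite{BHu} to characterize the sine and Airy processes through the quadratic hierarchy. The use of normal families of kernels follows Lubinsky \cite{Lu}. To these we add a concentration inequality valid for every polynomial ensemble, which justifies the higher loop equation down to the local scale, and an elementary bound on vertical lines which selects its solution.

The plan is the following.
\begin{itemize}
\item Section \ref{sec:model} defines the models, relates the kernel to a ratio of characteristic polynomials and proves the concentration inequality.
\item Section \ref{sec:loop} derives the loop equation for this ratio and extracts the spectral curve from it.
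\item Section \ref{sec:sol} solves the equation on the local scale: in the bulk, at a simple branch-point, and at a branch-point with $n_b=2$.
\item Appendix \ref{app:mom} contains the estimates on moments, and appendix \ref{app:cpt} the details of a compactness argument.
\end{itemize}

\section{The Two-Matrix Model}\label{sec:model}

The matrices $A$ and $B$ are Hermitian of size $N$. The potential $V$ is a real polynomial of even degree at least two with positive leading coefficient. We consider two cases.
\begin{itemize}
\item {\em Two matrices} ($\varepsilon=1$). The law is \eqref{eq:model}, $W$ is a polynomial of the same kind as $V$, and they are not both quadratic. A coupling constant can be absorbed into $B$. We put ${\rm d}\nu(B)=e^{-N\tr W(B)}{\rm d}B$.
\item {\em External source} ($\varepsilon=0$). The law is proportional to $e^{-N\tr(V(A)-AB)}{\rm d}A\,{\rm d}\nu(B)$, where $\nu$ is the invariant measure on the unitary orbit of a fixed Hermitian matrix. Here $W'$ denotes a non-constant real polynomial with $W'(B)=0$. The eigenvalues of $A$ have the same law as when $B$ is held fixed.
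\end{itemize}
The coefficients of $V$ and of $W'(y)=\sum_kt_ky^k$ may depend on $N$. The degrees are then fixed, and the coefficients converge to those of polynomials of the same degrees satisfying the same hypotheses. We write $\|\cdot\|_n$ for the $L^n$ norm of a random variable, and $C$ for constants independent of $N$.

The joint density $P_N$ of the eigenvalues $a_1,\dots,a_N$ of $A$ has two useful forms. Let $\Delta$ be the Vandermonde determinant. By unitary invariance,
\begin{equation}\label{eq:F}
 P_N(a)\propto\Delta(a)^2\,e^{-N\sum_iV(a_i)+F(a)},\qquad F(a)=\log\int e^{N\sum_ia_iB_{ii}}\,{\rm d}\nu(B).
\end{equation}
The function $F$ is symmetric and convex. The function $e^F$ is entire and satisfies $|e^{F(a)}|\le e^{F(\re a)}$. By the Harish-Chandra--Itzykson--Zuber formula \cite{IZ,EM} we also have
\begin{equation}\label{eq:PE}
 P_N(a)\propto\Delta(a)\,\det\big[f_j(a_i)\big]_{i,j=1}^N .
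\end{equation}
For $\varepsilon=1$ one takes $f_j(x)=\int y^{j-1}e^{-N(V(x)+W(y)-xy)}{\rm d}y$. For $\varepsilon=0$ the $f_j$ are the functions $x^ke^{-N(V(x)-bx)}$, with $b$ an eigenvalue of $B$ and $k$ less than its multiplicity.

A probability density of the form \eqref{eq:PE}, where the $f_j$ have all moments, is called a {\em polynomial ensemble}. For a function $f$ of polynomial growth let $\Pi f$ be the polynomial of degree less than $N$ such that $\int(f-\Pi f)f_j=0$ for all $j$. Writing $(\Pi f)(z)=\int K_N(z,x)f(x)\,{\rm d}x$, the correlation functions are $\det[K_N(x_i,x_j)]$ \cite{Bo}. In our two models $K_N$ is entire in both variables.

\subsection{The ratio of characteristic polynomials}

For $z\in\C$ and $w\notin\R$ put $G_w=(w-A)^{-1}$ and
\begin{equation}
 \xi(z,w)=\frac{\det(z-A)}{\det(w-A)},\qquad \Phi(z,w)=\av{\xi(z,w)},\qquad \Psi(z,w)=\frac{\Phi(z,w)}{z-w}.
\end{equation}
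In any polynomial ensemble one has the known formula \cite{DF,De}
\begin{equation}\label{eq:PsiK}
 \Psi(z,w)=\frac1{z-w}+\int\frac{K_N(z,x)}{w-x}\,{\rm d}x .
\end{equation}
To see it, note that $\Phi(\cdot,w)$ is the average characteristic polynomial, up to a constant factor, for the weights $f_j(x)/(w-x)$. It is orthogonal to these weights, because antisymmetrizing in $N+1$ variables produces a determinant with a repeated row. Thus $\Psi(x,w)$ is orthogonal to every $f_j(x)$. It also differs from $1/(x-w)$ by a polynomial of degree less than $N$, so it equals $(1-\Pi)\frac1{x-w}$.

Expanding $\xi/(z-w)$ in partial fractions in $w$ and comparing with \eqref{eq:PsiK} gives
\begin{equation}\label{eq:Kprob}
 K_N(z,x)=N\int\prod_{i=2}^N\frac{z-a_i}{x-a_i}\;P_N(x,a_2,\dots,a_N)\,{\rm d}a_2\cdots{\rm d}a_N .
\end{equation}

\subsection{Concentration}

In this section we want to prove that in every polynomial ensemble
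\begin{equation}\label{eq:var}
 \big\|\tr G_z-\av{\tr G_z}\big\|_2^2=\frac{1-|\Phi(z,\bar z)|^2}{4(\im z)^2}\le\frac1{4(\im z)^2}.
\end{equation}
The equality is a two-point determinantal formula of the type found in \cite{BeE2}. For concentration in orthogonal polynomial ensembles, where the kernel is Hermitian, see \cite{BD}.

Let $f(x)=1/(z-x)$ and $g(x)=1/(w-x)$. The covariance of $\tr G_z$ and $\tr G_w$ is the trace of $\Pi f(1-\Pi)g$ on the polynomials of degree less than $N$. For such a polynomial $h$,
\[
 (1-\Pi)(gh)=h(w)(1-\Pi)g=-h(w)\Psi(\cdot,w).
\]
The operator therefore has rank at most one, and its trace is $-\big(\Pi(f\Psi(\cdot,w))\big)(w)$. With $R=\Pi g$ we have
\[
 f(x)\Psi(x,w)=\Psi(z,w)f(x)-\frac{g(x)}{z-w}+\frac{R(x)-R(z)}{z-x},
\]
and the last term is fixed by $\Pi$. Applying $\Pi$ and evaluating at $w$ gives $\Psi(z,w)\Psi(w,z)+(z-w)^{-2}$. The covariance is thus
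\begin{equation}
 \frac{\Phi(z,w)\Phi(w,z)-1}{(z-w)^2},
\end{equation}
and \eqref{eq:var} is the case $w=\bar z$.

Now let $\gamma$ be a complex measure on $\C\setminus\R$, and put
\[
 S=\re\int\tr G_z\,{\rm d}\gamma(z),\qquad L=\int\frac{|{\rm d}\gamma(z)|}{|\im z|}<\infty .
\]
The variable $S$ is a bounded linear statistic, so multiplying \eqref{eq:PE} by $e^{tS}$ and normalizing gives another polynomial ensemble. By \eqref{eq:var} and Minkowski's inequality, $S$ has variance at most $L^2/4$ in each of them. This variance is the second derivative of $\log\av{e^{tS}}$. Hence
\begin{equation}\label{eq:subg}
 \av{e^{t(S-\av S)}}\le e^{t^2L^2/8}\qquad(t\in\R).
\end{equation}
We use this in two situations. The first is $\xi(z,w)=\exp\int_w^z\tr G$ for $z,w$ in the upper half-plane, where $L$ is the hyperbolic length of the path of integration. The second is $S=\tr f(A)$ with $f\in C_c^\infty(\R)$, where the Helffer--Sj\"ostrand formula provides a measure $\gamma$ with $L$ depending only on $f$.

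\section{Loop equations and spectral curve}\label{sec:loop}

\subsection{Definitions}

For a matrix-valued function $Y(A,B)$ put $\nabla_Y=\sum Y_{ij}\pd_{A_{ij}}$ and $\dv Y=\sum\pd_{A_{ij}}Y_{ij}$. Integration by parts in $A$ gives, for a scalar function $Q$,
\begin{equation}\label{eq:ibpA}
 \av{Q\,\hbar\tr\big(Y(V'(A)-B)\big)}=\hbar^2\av{Q\dv Y+\nabla_YQ}.
\end{equation}
If $Q$ depends only on $A$ we also have
\begin{equation}\label{eq:ibpB}
 \av{Q\tr\big(G_z(W'(B)-\varepsilon A)\big)}=0 .
\end{equation}
This is integration by parts in $B$ when $\varepsilon=1$, and the relation $W'(B)=0$ when $\varepsilon=0$.

Appendix \ref{app:mom} shows that the moments $T_{jk}=\hbar\tr A^jB^k$ satisfy, for all $j,k,n$,
\begin{equation}\label{eq:mom}
 \|T_{jk}\|_n\le C,\qquad \big\|T_{jk}-\av{T_{jk}}\big\|_n\le C\hbar^{9/10},
\end{equation}
and that the real numbers $\av{T_{jk}}$ converge along our sequence. In particular $E_N$ converges to a polynomial $E$. We define
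\begin{equation}
 m_N(z)=\hbar\av{\tr G_z},\qquad \pi_k(x)=\hbar\tr\frac{V'(x)-V'(A)}{x-A}B^k,
\end{equation}
\begin{equation}
 u_k=\frac{\hbar\av{\xi(z,w)\tr G_zB^k}}{z-w},\qquad v_k=\frac{\hbar\av{\xi(z,w)\tr G_wB^k}}{z-w},\qquad
 D=\hbar\pd_z,\qquad D'=-\hbar\pd_w .
\end{equation}
For a polynomial $H(x,\sigma)$ let $H[x;\sigma,\sigma']=(H(x,\sigma)-H(x,\sigma'))/(\sigma-\sigma')$, and put
\begin{equation}
\begin{split}
 \LL(H)&=H(z,D)\Psi+\frac{\hbar}{z-w}\,H[z;D,D']\Psi,\\
 \LL'(H)&=H(w,D')\Psi+\frac{\hbar}{z-w}\,H[w;D,D']\Psi .
\end{split}
\end{equation}
Derivatives always stand to the right of their coefficients.

We also need a notation for errors. Fix $M$ and consider a point $z_0$ such that
\begin{equation}\label{eq:z0}
 |z_0|\le M,\qquad \eta=\im z_0\ge\hbar/M,\qquad |m_N(z_0)|\le M .
\end{equation}
Since $m_N$ maps the upper half-plane to the lower one, the Schwarz--Pick lemma gives
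\begin{equation}\label{eq:pick}
 |m_N(z)-m_N(z_0)|\le2\,|\im m_N(z_0)|\qquad\text{for }|z-z_0|\le\eta/2 .
\end{equation}
Let $h(z,w)$ be holomorphic for $z\ne w$ in the disc $|z-z_0|<\eta/2$. We write $h=\OO(\delta)$ if
\[
 |h(z,w)|\le C\,\delta\,\eta^{-1}\,\Big|\exp\Big(N\int_w^zm_N\Big)\Big|
\]
whenever $\big((z-z_0)/\eta,(w-z_0)/\eta\big)$ stays in a fixed compact subset of the rescaled domain. The constant may depend on this subset and on $M$, but not on $N$ or $z_0$. By \eqref{eq:pick} and the Cauchy estimates, the class $\OO(\delta)$ is preserved by $D$, by $D'$, by multiplication by $\hbar/(z-w)$ and by multiplication by polynomials with bounded coefficients. By \eqref{eq:subg},
\begin{equation}\label{eq:xi2}
 \Big\|\xi(z,w)\exp\Big(-N\int_w^zm_N\Big)\Big\|_2\le C
\end{equation}
on the whole disc. In particular $\Psi=\OO(1)$.

\subsection{The loop equations}

Take $Q=\xi$ and $Y=G_zB^k$ in \eqref{eq:ibpA}. We have $\dv Y=\tr G_z\tr G_zB^k$ and $\nabla_Y\xi=\xi\tr\big((G_w-G_z)G_zB^k\big)$. Therefore
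\[
 \xi\dv Y+\nabla_Y\xi=\pd_z\big(\xi\tr G_zB^k\big)+\xi\,\frac{\tr G_wB^k-\tr G_zB^k}{z-w}.
\]
The choice $Y=G_wB^k$ is treated in the same way. We obtain two exact recursions,
\begin{equation}\label{eq:rec}
\begin{split}
 u_{k+1}&=V'(z)u_k-\Big(Du_k+\frac{\hbar}{z-w}v_k\Big)-\frac{\av{\xi\,\pi_k(z)}}{z-w},\\
 v_{k+1}&=V'(w)v_k-\Big(D'v_k+\frac{\hbar}{z-w}u_k\Big)-\frac{\av{\xi\,\pi_k(w)}}{z-w}.
\end{split}
\end{equation}
By \eqref{eq:mom} and \eqref{eq:xi2}, the last terms equal $\av{\pi_k(z)}\Psi$ and $\av{\pi_k(w)}\Psi$ up to $\OO(\hbar^{9/10})$.

Define $H_0=\sigma$ and $H_{k+1}=(V'(x)-\sigma)H_k-\av{\pi_k(x)}$. We claim that
\begin{equation}\label{eq:uk}
 u_k=\LL(H_k)+\OO(\hbar^{9/10}),\qquad v_k=\LL'(H_k)+\OO(\hbar^{9/10}).
\end{equation}
For $k=0$ these equalities are exact. For the induction step it suffices to check that
\begin{equation}\label{eq:step}
 D\LL(H)+\frac\hbar{z-w}\LL'(H)=\LL(\sigma H)+\OO(\hbar),\qquad
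 D'\LL'(H)+\frac\hbar{z-w}\LL(H)=\LL'(\sigma H)+\OO(\hbar).
\end{equation}
Moving a derivative past a coefficient of $H$ costs $\OO(\hbar)$. So does exchanging $z$ and $w$ in a coefficient, in any term that carries the factor $\hbar/(z-w)$. In each identity the two terms proportional to $\hbar^2/(z-w)^2$ cancel. What remains is the product rule
\[
 (\sigma H)[x;\sigma,\sigma']=\sigma H[x;\sigma,\sigma']+H(x,\sigma')=\sigma'H[x;\sigma,\sigma']+H(x,\sigma).
\]

The recursion is closed by \eqref{eq:ibpB}, which reads $\sum_kt_ku_k=\varepsilon(zu_0-\Psi)$, and similarly for $v_k$. Summing the recursion for $H_k$ shows that $\sum_kt_kH_k-\varepsilon(x\sigma-1)$ is the polynomial \eqref{eq:EN}. We arrive at the {\em higher loop equations}
\begin{equation}\label{eq:master}
 \LL(E_N)=\OO(\hbar^{9/10}),\qquad \LL'(E_N)=\OO(\hbar^{9/10}).
\end{equation}
Their order is the number of sheets of the curve. All the mixed observables have been eliminated, and the unknown moments enter only through the coefficients of $E_N$.

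\subsection{Spectral curve}

Let $z_0$ satisfy \eqref{eq:z0} and let $\sigma_*$ be a bounded real number. Write
\[
 E_N(z_0,\sigma_*+\lambda)=\sum_jc_j\lambda^j,\qquad d=|m_N(z_0)-\sigma_*|,\qquad\theta=\hbar/\eta .
\]
We want to prove that
\begin{equation}\label{eq:riccati}
 |E_N(z_0,m_N(z_0))|\le C\theta\sum_{j\ge1}|c_j|\,(d+\theta)^{j-1}+C\hbar^{9/10}.
\end{equation}
Put $\Theta=\Phi\exp(-N\int_w^zm_N)$. By \eqref{eq:xi2} this function is bounded when both variables are in the disc, and it equals $1$ on the diagonal. Hence $|\Theta|\ge1/2$ at $(z,w)=(z_0,z_0+c\eta)$, for a small absolute constant $c>0$. We evaluate the first equation \eqref{eq:master} at this point.

After conjugation by the exponential, $D-\sigma_*$ becomes $m_N(z)-\sigma_*+\hbar\pd_z$ and $D'-\sigma_*$ becomes $m_N(w)-\sigma_*-\hbar\pd_w$. They act on $\Theta/(z-w)$. By \eqref{eq:pick} we have $|m_N-\sigma_*|\le3d$ on the disc, and by the Cauchy estimates each $\hbar\pd$ contributes a factor at most $C\theta$. The terms of $E_N(z_0,D)$ without any derivative give $E_N(z_0,m_N(z_0))\,\Theta/(z-w)$. Every other term contains a derivative or the factor $\hbar/(z-w)$. This proves \eqref{eq:riccati}.

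At a fixed $z_0$ the right-hand side tends to zero. The Stieltjes transform $m$ of the limiting distribution therefore satisfies
\begin{equation}
 E(z,m(z))=0 .
\end{equation}
The leading coefficient of $E$ in $\sigma$ is a non-zero constant. At each real point $m$ thus has a Puiseux expansion without negative powers, and it extends to a locally H\"older function on the closed upper half-plane. The limiting distribution has the density $\rho=-\im m/\pi$, as stated in the introduction.

\section{Solution of the loop equations on the local scale}\label{sec:sol}

We now assume one of the hypotheses (a), (b), (c) and pass to the variables $z=x_N+\ell\zeta$, $w=x_N+\ell\omega$. The rescaled eigenvalues are $\alpha_i=(a_i-x_N)/\ell$. Put
\begin{equation}
 \widehat\xi=e^{-N\sigma_N\ell(\zeta-\omega)}\xi,\qquad \widehat\Phi_N=\langle\widehat\xi\,\rangle,\qquad
 \widehat\Psi_N=\frac{\widehat\Phi_N}{\zeta-\omega},\qquad g_N(\omega)=N\ell\,\big(m_N(w)-\sigma_N\big).
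\end{equation}

\subsection{The resolvent near $x_0$}\label{sec:res}

We first show that $g_N$ is bounded at one fixed point of the upper half-plane. Let $z_0=x_N+i\eta$.

In case (a), let $k$ be the multiplicity of $m(x_0)$ as a root of $E(x_0,\cdot)$. Choose $\delta>0$ such that no other root lies within distance $\delta$ of it. Whenever $\hbar\le\eta\le1$ and $|m_N(z_0)-m(x_0)|\le\delta$, equation \eqref{eq:riccati} gives
\begin{equation}\label{eq:bulklaw}
 |m_N(z_0)-m(x_0)|^k\le C(\hbar/\eta+\eta)+o(1),
\end{equation}
with $o(1)$ uniform in $\eta$. Fix $\eta_0$ small and $R_0$ large. For large $N$ the hypothesis holds at $\eta=\eta_0$, and the right-hand side is less than $\delta^k$ on $[R_0\hbar,\eta_0]$. By continuity in $\eta$, \eqref{eq:bulklaw} holds on this whole interval.

In cases (b) and (c), take $\sigma_*=\sigma_N$ and $\ell\le\eta\le1$, and put $\beta=\eta^{1/r}$. From \eqref{eq:centre} and the boundedness of $\tau_N$ we get
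\[
 |c_j|\le C\beta^{r-j}\quad(j<r),\qquad\theta\le C\beta,\qquad\hbar^{9/10}\le C\beta^r .
\]
Also $|c_r|$ is bounded below when $\eta$ is small. So there is $\delta>0$ such that, for small $\eta$ and $d\le\delta$, equation \eqref{eq:riccati} implies
\[
 d^{\,r}\le C\beta(d+\beta)^{r-1},\qquad\text{and hence}\qquad d\le C\eta^{1/r}.
\]
We have $d\le\delta$ at a small fixed $\eta_0$, and the same continuity argument propagates the bound down to $\eta=\ell$. Since $N\ell\cdot\ell^{1/r}$ is constant, $g_N(i)$ is bounded.

In every case $g_N$ maps the upper half-plane to the lower one. A bound at one point therefore gives
\begin{equation}\label{eq:gbound}
 |g_N(\omega)|\le C\,\frac{1+|\omega|^2}{\im\omega}\qquad(\im\omega>0).
\end{equation}
In particular \eqref{eq:z0} holds at $z_0=x_N+i\ell$.

\subsection{The limit functions}

Let $\widehat\Phi_N^+$ be the restriction of $\widehat\Phi_N$ to $\im\omega>0$, and $\widehat\Phi_N^-(\zeta,\omega)=\overline{\widehat\Phi_N^+(\bar\zeta,\bar\omega)}$ its restriction to $\im\omega<0$. By \eqref{eq:PsiK} and the Plemelj formula both extend to entire functions, and
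\begin{equation}\label{eq:jump}
 \widehat K_N(\zeta,\omega)=\frac{\widehat\Phi_N^-(\zeta,\omega)-\widehat\Phi_N^+(\zeta,\omega)}{2\pi i\,(\zeta-\omega)} .
\end{equation}
In appendix \ref{app:cpt} we deduce from \eqref{eq:subg} and \eqref{eq:gbound} that $\widehat\Phi_N^+$ is bounded on compact subsets of $\C^2$, uniformly in $N$. By Montel's theorem it is enough to identify the limit along any subsequence on which $\widehat\Phi_N^+\to\widehat\Phi$ and $g_N\to g$ locally uniformly.

The function $\widehat\Phi$ is entire and equals $1$ on the diagonal. Put
\begin{equation}
 \widehat\Psi=\frac{\widehat\Phi}{\zeta-\omega},\qquad X=(\pd_\zeta+\pd_\omega)\widehat\Psi .
\end{equation}
Then $X$ is also entire. For $\im\omega>0$ it is the limit of
\[
 (\pd_\zeta+\pd_\omega)\widehat\Psi_N=-\Big\langle\widehat\xi\,\sum_i\frac1{(\zeta-\alpha_i)(\omega-\alpha_i)}\Big\rangle .
\]
Suppose that $\re\zeta=\re\omega$ and $|\im\zeta|\le\im\omega$. The exponential in $\widehat\xi$ then has modulus one, and $|\zeta-\alpha_i|\le|\omega-\alpha_i|$ for all $i$. The $i$-th term is thus bounded by $|\omega-\alpha_i|^{-2}$. This gives the {\em vertical bound}
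\begin{equation}\label{eq:vert}
 |X(\zeta,\omega)|\le\frac{|\im g(\omega)|}{\im\omega}\qquad(\re\zeta=\re\omega,\ \ |\im\zeta|\le\im\omega).
\end{equation}
By \eqref{eq:gbound} the right-hand side grows at most polynomially for $\im\omega\ge1$.

\subsection{Points of positive density}

On the bulk scale all the sheets survive in \eqref{eq:master}, and the roots of $E(x_0,\cdot)$ may be multiple or have equal real parts. We reduce to the two sheets that meet along the support by using the convexity of $F$.

Let $b_i=\hbar\,\pd F/\pd a_i$. This is the conditional expectation, given $A$, of the $i$-th diagonal entry of $B$ in the eigenbasis of $A$. Since $F$ is symmetric and convex,
\begin{equation}\label{eq:mono}
 a_i<a_j\quad\Longrightarrow\quad b_i\le b_j .
\end{equation}
Put $b(x)=V'(x)-2\re m(x)$, with the limiting potential, and $b_0=b(x_0)$. Say that an event is {\em overwhelming} if its complement has probability $O(N^{-n})$ for every $n$. Appendix \ref{app:mom} shows that for $f\in C_c^\infty(\R)$, with overwhelming probability,
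\begin{equation}\label{eq:force}
 \hbar\sum_if(a_i)\approx\int f\rho,\qquad\hbar\sum_if(a_i)\,b_i\approx\int fb\rho
\end{equation}
to within any prescribed accuracy.

Given $\delta'>0$, choose $\delta$ so that $\rho>0$ and $|b-b_0|<\delta'/2$ on $[x_0-2\delta,x_0+2\delta]$. Apply \eqref{eq:force} to two non-zero functions $f_\pm\ge0$, supported in $(x_0+\delta,x_0+2\delta)$ and in $(x_0-2\delta,x_0-\delta)$. If $|a_i-x_0|\le\delta$, then by \eqref{eq:mono} $b_i$ lies between the two weighted means $\sum_jf_\pm(a_j)b_j/\sum_jf_\pm(a_j)$. So with overwhelming probability $|b_i-b_0|\le\delta'$ for all these $i$, and then
\[
 \sum_i\frac{|b_i-b_0|}{1+\alpha_i^2}\le\delta'\sum_i\frac1{1+\alpha_i^2}+\frac{C}{N^2\delta^2}\sum_i|b_i-b_0| .
\]
The first sum on the right is bounded in $L^2$, by \eqref{eq:var} and \eqref{eq:gbound}. The variable $\hbar\sum|b_i|$ is bounded in every $L^n$ by \eqref{eq:mom}, and this also controls the exceptional event. Since $\delta'$ is arbitrary,
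\begin{equation}\label{eq:forcezero}
 \Big\|\sum_i\frac{|b_i-b_0|}{1+\alpha_i^2}\Big\|_2\to0 .
\end{equation}

We now compute $(u_1-v_1)-b_0(u_0-v_0)$ in two ways, for $\zeta\ne\omega$ near $i$. By definition it equals
\[
 -\hbar\Big\langle\xi\sum_i\frac{b_i-b_0}{(z-a_i)(w-a_i)}\Big\rangle .
\]
After multiplication by $\ell\,e^{-N\sigma_0(z-w)}$ this tends to zero, by \eqref{eq:xi2} and \eqref{eq:forcezero}. By \eqref{eq:uk} it also equals $\big(H(z,D)-H(w,D')\big)\Psi+\OO(\hbar^{9/10})$, where
\[
 H=H_1-b_0H_0=(V'(x)-b_0-\sigma)\sigma-\av{\pi_0(x)}.
\]
As $V'(x_0)-b_0=2\sigma_0$, this polynomial tends to a constant minus $(\sigma-\sigma_0)^2$ when $x\to x_0$ and $N\to\infty$. We conclude that
\begin{equation}
 (\pd_\zeta^2-\pd_\omega^2)\widehat\Psi=0 .
\end{equation}

This says that $X$ depends only on $\zeta+\omega$. By \eqref{eq:bulklaw} we have $g(i\eta)\to-i\pi$ as $\eta\to\infty$. By the Schwarz--Pick lemma the same holds for $g(u+i\eta)$, locally uniformly in $u\in\R$. Taking $\omega=u+i\eta$, $\zeta=\bar\omega$ and $\eta\to\infty$ in \eqref{eq:vert} shows that $X=0$. Therefore $\widehat\Phi$ depends only on $\zeta-\omega$.

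Finally evaluate $\widehat\Phi$ at $(u+i\eta,i\eta)$. The hyperbolic distance between these two points tends to zero as $\eta\to\infty$, so \eqref{eq:subg} gives
\[
 \widehat\Phi(u+i\eta,i\eta)=(1+o(1))\exp\int_{i\eta}^{u+i\eta}g\ \longrightarrow\ e^{-i\pi u}.
\]
Hence $\widehat\Phi=e^{-i\pi(\zeta-\omega)}$, and \eqref{eq:jump} gives \eqref{eq:sine}. This proves (a).

\subsection{Reduction at a non-singular branch-point}

At a branch-point we keep exactly the $r$ sheets that meet, as in \cite{PF}. Put $p(\lambda)=\lambda^2$ for $r=2$ and $p(\lambda)=\lambda^3-\tau\lambda$ for $r=3$. Taylor's formula, with \eqref{eq:kappa}, \eqref{eq:centre} and \eqref{eq:tau}, gives the coefficientwise limit
\begin{equation}\label{eq:taylor}
 \ell^{-1}E_N\big(x_N+\ell\zeta,\ \sigma_N+\hbar\lambda/\ell\big)\longrightarrow-\pd_xE(x_0,\sigma_0)\,\big(p(\lambda)-\zeta\big).
\end{equation}
The other sheets contribute only to the non-zero constant factor. In the new variables, after conjugation by $e^{N\sigma_N(z-w)}$, the operators $D$ and $D'$ become $\sigma_N+(\hbar/\ell)\pd_\zeta$ and $\sigma_N-(\hbar/\ell)\pd_\omega$. Since $\hbar^{9/10}/\ell\to0$, the equations \eqref{eq:master} at $z_0=x_N+i\ell$ tend to
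\begin{equation}\label{eq:local}
 \big(p(\pd_\zeta)-\zeta\big)\widehat\Psi=-\frac{\BB\widehat\Psi}{\zeta-\omega}=\big(p(-\pd_\omega)-\omega\big)\widehat\Psi,
 \qquad\BB=\frac{p(\pd_\zeta)-p(-\pd_\omega)}{\pd_\zeta+\pd_\omega}.
\end{equation}
Here $\BB$ is a differential operator with constant coefficients. These equations hold first for $\zeta\ne\omega$ near $i$, and then everywhere by analytic continuation.

The equality of the outer members of \eqref{eq:local} reads
\begin{equation}\label{eq:CD}
 \widehat\Phi=\BB X .
\end{equation}
Now apply $\pd_\zeta+\pd_\omega$ to \eqref{eq:local}. The middle member becomes $-\BB X/(\zeta-\omega)=-\widehat\Psi$. This cancels the term that comes from differentiating $\zeta$, or $\omega$, in the outer members. The variables separate:
\begin{equation}\label{eq:ode}
 p(\pd_\zeta)X=\zeta X,\qquad p(-\pd_\omega)X=\omega X .
\end{equation}
Thus $X=\sum_{k=1}^r\psi_k(\zeta)\phi_k(\omega)$, where the $\psi_k$ are a basis of solutions of the first equation and the $\phi_k$ solve the second. Choose $r$ points of the segment $[0,i]$ at which the matrix of values of the $\psi_k$ is invertible. Then \eqref{eq:vert} shows that each $\phi_k$ is polynomially bounded on the positive imaginary axis.

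We recall the classical asymptotics of the second equation \eqref{eq:ode} \cite{Wa}. Along $\omega=i\eta$ it has a basis of solutions that behave, up to a power of $\eta$, like $\exp(-\int\lambda\,{\rm d}\omega)$, where $\lambda$ runs over the roots of $p(\lambda)=\omega$. For $r=2,3$ exactly one root has negative imaginary part, and the corresponding solution $\phi$ decays. The others grow faster than any power. For $r=3$ the two growing solutions oscillate with opposite phases, so no non-zero combination of them is polynomially bounded. It follows that
\begin{equation}\label{eq:prod}
 X(\zeta,\omega)=\psi(\zeta)\,\phi(\omega)
\end{equation}
for some solution $\psi$ of the first equation. It remains to find $\psi$. By \eqref{eq:vert}, the product $\psi(u)\phi(u+i)$ is polynomially bounded for $u\in\R$.

\subsection{Simple branch-points}

For $r=2$ we have $\BB=\pd_\zeta-\pd_\omega$, and the decaying solution is
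\[
 \phi=\pi(i\Ai-\Bi),
\]
a multiple of $\Ai(e^{-2\pi i/3}\omega)$. Its modulus at $u+i$ grows faster than any power as $u\to+\infty$. So $\psi$ is bounded on the positive axis and is a multiple of $\Ai$. The condition $\widehat\Phi(\omega,\omega)=1$, with \eqref{eq:CD} and the Wronskian $\Ai\Bi'-\Ai'\Bi=1/\pi$, gives $\psi=\Ai$. Therefore
\[
 \widehat\Phi=\Ai'(\zeta)\phi(\omega)-\Ai(\zeta)\phi'(\omega).
\]
Since $\big(\overline{\phi(\bar\omega)}-\phi(\omega)\big)/2\pi i=-\Ai(\omega)$, equation \eqref{eq:jump} gives \eqref{eq:airy}. This proves (b).

\subsection{A branch-point with $n_b=2$}

For $r=3$ we have $\BB=\pd_\zeta^2-\pd_\zeta\pd_\omega+\pd_\omega^2-\tau$. The function
\begin{equation}
 \phi(\omega)=-\int_{\cal C}e^{\frac{\lambda^4}4-\frac{\tau\lambda^2}2-\omega\lambda}\,{\rm d}\lambda
\end{equation}
solves the second equation \eqref{eq:ode}. It is bounded on the positive imaginary axis because ${\cal C}$ lies in the closed lower half-plane. It is therefore the decaying solution.

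For large real $\omega=u$ the exponent has exactly one saddle point in the lower half-plane. It is asymptotic to $|u|^{1/3}e^{-2\pi i/3}$ for $u>0$ and to $|u|^{1/3}e^{-\pi i/3}$ for $u<0$. The critical value is not real, so the path of steepest descent through this point cannot meet the real axis, and it joins the two ends of ${\cal C}$. The shift $u\to u+i$ is a perturbation of lower order, and the saddle point method gives
\[
 \log|\phi(u+i)|\sim\tfrac38|u|^{4/3}\qquad(u\to\pm\infty).
\]
Hence $\psi$ is bounded on $\R$. The Fourier transform of a bounded solution of $\psi'''-\tau\psi'=\zeta\psi$ satisfies a first order equation without singular points. So $\psi$ is a multiple of the integral in \eqref{eq:pq}.

To fix the multiple, take $\psi$ as in \eqref{eq:pq} and evaluate $\BB(\psi\phi)$ on the diagonal. By \eqref{eq:ode} we have $(\pd_\zeta+\pd_\omega)\BB(\psi\phi)=(\zeta-\omega)\psi\phi$, so its value there is a constant. From $\pd_\tau\psi=\frac12\psi''$ and $\pd_\tau\phi=-\frac12\phi''$ we get
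\[
 \pd_\tau\big(\BB(\psi\phi)\big)=\tfrac12(\pd_\zeta-\pd_\omega)\big((\zeta-\omega)\psi\phi\big)-\psi\phi,
\]
which vanishes on the diagonal. We may thus set $\tau=\zeta=\omega=0$. With $I_k=\int_0^\infty s^ke^{-s^4/4}{\rm d}s$,
\[
 \psi(0)=\frac{I_0}\pi,\qquad\psi'(0)=0,\qquad\psi''(0)=-\frac{I_2}\pi,\qquad\phi(0)=-\sqrt2\,I_0,\qquad\phi''(0)=\sqrt2\,I_2 .
\]
The constant is $2\sqrt2\,I_0I_2/\pi=\sqrt2\,\Gamma(\frac14)\Gamma(\frac34)/2\pi=1$. So the multiple is $1$ and $\widehat\Phi=\BB(\psi\phi)$. Since $\big(\overline{\phi(\bar\omega)}-\phi(\omega)\big)/2\pi i=q(\omega)$, equation \eqref{eq:jump} gives \eqref{eq:pearcey}. This proves (c) and completes the proof of the theorem.

\medskip\noindent{\footnotesize{\bf Remark:} Take $V=x^2/2$ and a source with eigenvalues $\pm a$ of equal multiplicity. Then $E_N=\sigma((x-\sigma)^2-a^2)-x+\sigma$. For $a\to1$ we find $\kappa=1$, $x_N=\sigma_N=0$, $\ell=N^{-3/4}$ and $\tau_N=\sqrt N(a^2-1)$. This is the scaling of \cite{BK}.}

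\section{Conclusion}

We have proved sine, Airy and Pearcey universality for the two-matrix model, and for the model with an external source, with arbitrary polynomial potentials. The bulk result holds at every point of positive density. The edge and cusp results depend only on the spectral curve near one non-singular point, and the order of the loop equation that governs them is the number of sheets meeting there.

We have not treated singular points of the curve at which the density vanishes, where kernels of Painlev\'e type are known to occur \cite{DG}. Nor have we shown that $\tau_N\to0$ for fixed potentials having a cusp; this would require a rate of convergence for $E_N$. The inequality \eqref{eq:subg} holds for all polynomial ensembles, so we expect the method to apply to other models with a closed higher loop equation, such as the chain of matrices.

\appendix

\section{Moments and their fluctuations}\label{app:mom}

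\subsection{Bounds}

Take $Q=1$ and $Y=A^{2k-1}$ in \eqref{eq:ibpA}. By H\"older's inequality $\hbar^2\dv Y\le(2k-1)T_{2k-2,0}$. For $\varepsilon=1$ add the corresponding identity for $B$. We have $\tr f(A)h(B)=\sum_{i,j}f(a_i)h(y_j)|U_{ij}|^2$, where the $y_j$ are the eigenvalues of $B$ and $U$ is unitary. So pointwise inequalities in two real variables can be applied under the trace. Since $V$ and $W$ are not both quadratic,
\[
 x^{2k-1}(V'(x)-y)+y^{2k-1}(W'(y)-x)-(2k-1)(x^{2k-2}+y^{2k-2})\ge x^{2k}/C+y^{2k}/C-C .
\]
It follows that $\av{T_{2k,0}+T_{0,2k}}\le C$. For $\varepsilon=0$ the matrix $B$ is bounded, and the identity for $A$ suffices. By the inequalities of Jensen and H\"older, the normalized trace of any word in $A$ and $B$ is then bounded in every $L^n$. In particular the mean eigenvalue distributions are tight, and their weak convergence implies that each $\av{T_{j0}}$ converges.

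\subsection{Fluctuations}

Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$. For $j\ge1$ put $R=N^{1/(10j)}$ and $f(x)=x^j\chi(x/R)$. The quantity $L$ in \eqref{eq:subg} is invariant under dilations, so for this function $L\le CR^j$. The fluctuation of $\hbar\tr f(A)$ is thus at most $C\hbar^{9/10}$ in every $L^n$. Moreover $|T_{j0}-\hbar\tr f(A)|\le CR^{j-2k}T_{2k,0}$ for every $k\ge j$. Taking $k$ large proves \eqref{eq:mom} for $T_{j0}$.

For $Y=A^jB^k$, or $Y=f(A)$ with real $f\in C_c^\infty(\R)$, consider the real random variable
\[
 {\cal D}_Y=\hbar\tr\big(Y(V'(A)-B)\big)-\hbar^2\dv Y .
\]
The variable $\nabla_Y{\cal D}_Y$ is bounded in every $L^n$. In the first case it is a polynomial in normalized traces of words. In the second the flow of $Y$ moves each $a_i$ with velocity $f(a_i)$ and fixes the eigenvectors, which gives the bound $C(1+\hbar\tr|B|)$. Taking $Q={\cal D}_Y^{2n-1}$ in \eqref{eq:ibpA} we find
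\begin{equation}\label{eq:DY}
 \av{{\cal D}_Y^{2n}}=(2n-1)\hbar^2\av{{\cal D}_Y^{2n-2}\,\nabla_Y{\cal D}_Y},\qquad\text{so that}\qquad\|{\cal D}_Y\|_{2n}\le C\hbar .
\end{equation}

For $Y=A^jB^k$ the definition of ${\cal D}_Y$ reads
\[
 T_{j,k+1}=\hbar\tr V'(A)A^jB^k-\sum_{l+l'=j-1}T_{l0}T_{l'k}-{\cal D}_Y .
\]
Induction on $k$ now gives \eqref{eq:mom} and the convergence of $\av{T_{jk}}$.

For $Y=f(A)$, conditioning on $A$ in \eqref{eq:DY} shows that
\[
 \hbar\sum_if(a_i)\big(V'(a_i)-b_i\big)-\hbar^2\sum_{i,j}\frac{f(a_i)-f(a_j)}{a_i-a_j}
\]
has norm at most $C\hbar$ in every $L^n$; the diagonal terms of the double sum are $f'(a_i)$. By \eqref{eq:subg}, the empirical distribution lies in any given weak neighbourhood of $\rho$ with overwhelming probability. The double sum is then close to $2\int f\rho\,\re m$. This proves \eqref{eq:force}.

\section{Details of the compactness argument}\label{app:cpt}

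We prove that $\widehat\Phi_N^+$ is bounded on $|\zeta|,|\omega|\le R$, for any fixed $R\ge1$. Put $\zeta'=\re\zeta+iR$ and $\omega'=\re\omega+iR$.

\subsection{The ratio}

Let $\im\omega>0$. We have $|\widehat\xi(\zeta,\omega)|\le|\widehat\xi(\zeta',\omega)|$. The logarithm of $\widehat\xi(\zeta',\omega)$ is the integral of $\sum_i(\,\cdot-\alpha_i)^{-1}-N\sigma_N\ell$, whose mean is $g_N$, along the broken line from $\omega$ through $\omega'$ to $\zeta'$. The hyperbolic length of this line is at most $C\log(2+1/\im\omega)$. By \eqref{eq:gbound}, the integral of $|g_N|$ along it satisfies the same bound. So \eqref{eq:subg}, and complex conjugation for $\im\omega<0$, give
\begin{equation}\label{eq:logsq}
 \log\big\|\widehat\xi(\zeta,\omega)\big\|_2\le C\log^2\big(2+1/|\im\omega|\big).
\end{equation}
For the same reasons ${\cal S}=\sum_i(1+\alpha_i^2)^{-1}$ satisfies $\av{e^{t{\cal S}}}\le C$ for each fixed $t$.

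\subsection{The kernel}

Insert \eqref{eq:F} into \eqref{eq:Kprob}. For fixed $a_2,\dots,a_N$ put
\[
 h(u)=-NV(x_N+\ell u)+F(x_N+\ell u,a_2,\dots,a_N).
\]
The integrand of \eqref{eq:Kprob} is $\prod_{i\ge2}(\zeta-\alpha_i)(\omega-\alpha_i)\,e^{h(\omega)}$ times a non-negative factor independent of $\zeta$ and $\omega$. This representation holds for complex $\omega$ as well.

Let $u_0=\re\omega$ and $J=[u_0-1,u_0+1]$. We have $N\ell^2\le C$, the function $F$ is convex, and $|e^{F(a)}|\le e^{F(\re a)}$. Therefore
\[
 |e^{h(\omega)}|\le Ce^{h(u_0)},\qquad h(u_0)\le C+\frac12\int_Jh(u)\,{\rm d}u .
\]
For real $\alpha$ we also have
\[
 \log|\omega'-\alpha|\le\frac12\int_J\log|u-\alpha|\,{\rm d}u+\frac{C}{1+\alpha^2}.
\]
Indeed the difference between the logarithm and its average is bounded, and it is $O(\alpha^{-2})$ at infinity. Jensen's inequality now gives
\[
 \prod_{i\ge2}|\omega'-\alpha_i|^2\;|e^{h(\omega)}|\le C\exp\Big(\sum_{i\ge2}\frac{C}{1+\alpha_i^2}\Big)\int_J\prod_{i\ge2}(u-\alpha_i)^2\,e^{h(u)}\,{\rm d}u .
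\]
The last integrand is the joint density with the first eigenvalue placed at $u$, up to the factor set aside above. Use $|\zeta-\alpha_i|\le|\zeta'-\alpha_i|$ and $|\omega-\alpha_i|\le|\omega'-\alpha_i|$, and note that $|\zeta'-u|/|\omega'-u|$ is bounded above and below for $u\in J$. We obtain
\begin{equation}\label{eq:Kbound}
 |\widehat K_N(\zeta,\omega)|\le C\av{\#\{i:\alpha_i\in J\}\;e^{C{\cal S}}\;|\widehat\xi(\zeta',\omega')|}\le C .
\end{equation}
The last step uses $\#\{i:\alpha_i\in J\}\le C{\cal S}$, the Cauchy--Schwarz inequality and \eqref{eq:logsq}.

By \eqref{eq:jump}, \eqref{eq:logsq} and \eqref{eq:Kbound}, the entire function $\widehat\Phi_N^+$ satisfies
\[
 \log|\widehat\Phi_N^+(\zeta,\omega)|\le C\log^2\big(2+1/|\im\omega|\big)
\]
on both sides of the real axis, on every bounded set. The right-hand side is locally integrable in the $\omega$-plane, and the left-hand side is subharmonic in $\omega$. The mean value inequality over discs gives the required uniform bound.

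\end{document}
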